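\documentclass[12pt,oneside,a4paper,leqno]{article}
\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{propo}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\action}{\mathcal{A}}
\newcommand{\dt}{\,dt}

\begin{document}

\title{Symmetry and uniqueness of action-minimizing solutions of the
four-body problem in three-dimensional space: the Hip-Hop}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

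\begin{abstract}
The simplest constraint that makes the action of the $n$-body problem
coercive is the antisymmetry $x(t+\pi)=-x(t)$. For four equal masses in
space its minimizers are known to be collisionless and non-planar. It has
been an open question whether they coincide with the Hip-Hop of Chenciner
and Venturelli, which is found by imposing a further symmetry of order four.
We prove that they do, and that the minimizer is unique up to isometries,
time shifts and relabelling. More generally, we determine all minimizers
under the constraint $x(t+\pi)=Ax(t)$, for every $A\in O(3)$ for which the
problem is coercive. They form one continuous family, consisting of rotating
squares up to an explicit bifurcation point and of non-planar antiprisms from
there to the Hip-Hop. The non-planar minimizers are non-degenerate, which
also locates the minimizers for nearly equal masses. The proofs use no
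computer assistance.

\vspace{12pt}
\noindent\emph{MSC Subj.\ Class}: Primary 70F10; Secondary 70G75, 37C80, 37J46.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many periodic solutions of the $n$-body problem have been obtained by
minimizing the Lagrangian action among loops with a prescribed symmetry.
After the work of Marchal \cite{marchal} and of Ferrario and Terracini
\cite{FT}, minimizers are known to exist and to be collisionless for large
classes of symmetry groups. This does not say which orbit the minimizer is.
Numerically it is often unique, and it often has symmetries that were not
imposed. Ferrario, who classified the groups of the spatial three-body
problem in \cite{ferrario}, calls this the phenomenon of ``more symmetries
than expected''. In his 2002 ICM address Chenciner wrote: ``Two global
questions seem to be out of reach at the moment: unicity and possible extra
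symmetries of minimizers'' \cite[p.~291]{chenICM}. His example for the first
question was the figure eight, whose uniqueness in its symmetry class is the
subject of the recent preprint \cite{eight}. His example for the second was
the Hip-Hop.

The problem is the following. Impose only the antisymmetry (or Italian
symmetry) $x(t+\pi)=-x(t)$, as in \cite{coti}. In the plane the minimizers
are relative equilibria \cite{chendesol}, and the same holds for three bodies
in space. For $n\geq4$ bodies in space they are non-planar \cite{chenkyoto}.
For four equal masses, Chenciner and Venturelli \cite{chenven} required in
addition that the configuration be at all times an \emph{antiprism}, that is,
of the form
\begin{equation}\label{eq:anti4}
x_j=\Bigl(\frac{i^j\,w}{\sqrt2},\ \frac{(-1)^j z}{2}\Bigr)\in\CC\oplus\R,
\qquad j=0,1,2,3 .
\end{equation}
The resulting minimizer is the Hip-Hop; orbits of this shape had been
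considered in \cite{DTW}. Does the form \eqref{eq:anti4} follow from
minimality alone? And does the minimizer have the ``brake'' property, that
its shape stops and then retraces its path? The purpose of this paper is to
answer both questions, and to prove uniqueness at the same time.

\begin{theo}\label{theo:1}
For four equal masses in $\R^3$, the minimizer of the action among all loops
with $x(t+\pi)=-x(t)$ is unique up to linear isometries of $\R^3$, time
shifts and permutations of the bodies. It is the Hip-Hop: a collisionless
solution of the form \eqref{eq:anti4}, with $w(-t)=\overline{w(t)}$,
$z(-t)=-z(t)$ and $z>0$ in $(0,\pi)$. In particular, its mutual distances are
even functions of $t-\pi/2$.
\end{theo}

This is the end point of a family of statements. For $A\in O(3)$ consider the
paths with $x(t+\pi)=Ax(t)$, and their action on $[0,\pi]$. If $A$ fixes a
line, then bodies at rest and far apart on this line show that the infimum is
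zero and is not attained. Otherwise, in suitable coordinates, $A$ is
\[
A_\theta(\zeta,z)=(e^{i\theta}\zeta,-z),\qquad 0<\theta\leq\pi .
\]
Let $\Lambda_\theta$ denote the corresponding space of paths. In the notation
of \cite{ferrario} this is the group $C_1^-$ in a frame rotating with angular
speed $\theta/\pi$; it is shown there that for three bodies the minimizers
are Lagrange triangles. Since $A_\pi=-1$, the case $\theta=\pi$ is the
antisymmetry.

\begin{theo}\label{theo:2}
Consider four equal masses, let $0<\theta\leq\pi$, and set
$\theta_*=\pi\sqrt{(4+\sqrt2)/8}$.
\begin{enumerate}
\item The minimizer $x^\theta$ of the action in $\Lambda_\theta$ is unique up
to linear isometries commuting with $A_\theta$, time shifts and permutations.
It is a collisionless solution of the form \eqref{eq:anti4}, with
$w(-t)=\overline{w(t)}$ and $z(-t)=-z(t)$.
\item If $\theta\leq\theta_*$, then $x^\theta$ is a uniformly rotating
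square. If $\theta>\theta_*$, then $z>0$ in $(0,\pi)$ and $x^\theta$ is
non-planar.
\item The family $x^\theta$ is continuous for $\theta\in(0,\pi]$ and real
analytic for $\theta\in(\theta_*,\pi]$.
\end{enumerate}
\end{theo}

The last theorem concerns the second variation and unequal masses.

\begin{theo}\label{theo:3}
Let $\theta_*<\theta\leq\pi$.
\begin{enumerate}
\item The kernel of the second variation of the action at $x^\theta$, in the
whole space $\Lambda_\theta$, is spanned by $\dot x^\theta$ and the fields
$\Omega x^\theta$, where $\Omega\in so(3)$ commutes with $A_\theta$.
\item For masses close enough to equal ones, $x^\theta$ continues
analytically to a collisionless non-planar local minimizer, one for each of
the six cyclic orders of the bodies. Up to isometries and time shifts, every
global minimizer is one of these.
\end{enumerate}
\end{theo}

In section \ref{sec:prelim} we fix the notation and recall that every path in
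$\Lambda_\theta$ passes through a coplanar configuration. At that instant the
bodies satisfy an affine relation $v$. In section \ref{sec:anti} we solve the
minimization problem among antiprisms, for any even number of bodies. The
minimizing antiprism provides time-dependent multipliers, which bound the
action of an arbitrary path from below by an explicit function of $v$ alone.
In section \ref{sec:vertical} we estimate the range of these multipliers, and
in section \ref{sec:relations} we show that in this range the function of $v$
is smallest at the relation satisfied by the square. Theorems \ref{theo:1}
and \ref{theo:2} are proved in section \ref{sec:main}, and theorem
\ref{theo:3} in section \ref{sec:nondeg}. Section \ref{sec:remarks} contains
some remarks.

We close the introduction with the earlier work closest to ours. Minimizers
among antiprisms were studied by Terracini and Venturelli \cite{TV}, and by
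Chenciner and F\'ejoz \cite{CF}, who constructed the vertical Lyapunov
families of the regular polygon, computed their frequencies (hence the number
$\theta_*$), and proposed to continue them globally as minimizers. Convexity
of the potential in the squared mutual distances was used in \cite{BT,CF} to
prove that certain relative equilibria are minimizers; here it is applied
along a non-rigid orbit. The device of adding squares of functions in
\ref{lem:min} is the hidden convexity familiar from \cite{BBL}. The weights
\eqref{eq:weights} have the form of Dziobek's equations for central
configurations \cite{dziobek}, on which Albouy's symmetry theorem for four
equal masses \cite{albouy} also rests. As far as we know, theorems
\ref{theo:1}--\ref{theo:3}, and the uniqueness and continuity in
\ref{propo:anti}, are new.

\section{Preliminaries}\label{sec:prelim}

Let $E=\R^3=\CC\oplus\R$; the two summands are called horizontal and
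vertical. By scaling we take unit masses. The configuration space, the
potential and the action are
\[
\X=\Bigl\{x=(x_0,\dots,x_3)\in E^4:\ \sum_jx_j=0\Bigr\},\qquad
U(x)=\sum_{j<k}\frac1{|x_j-x_k|},
\]
\[
\action(x)=\int_0^\pi\Bigl(\tfrac12|\dot x|^2+U(x)\Bigr)\dt ,
\]
where $|x|^2=\sum_j|x_j|^2$. The action is defined, with values in
$(0,+\infty]$, on
\[
\Lambda_\theta=\{x\in H^1_{loc}(\R,\X):\ x_j(t+\pi)=A_\theta x_j(t)\}.
\]
Paths with collisions are allowed. Both $\Lambda_\theta$ and $\action$ are
invariant under time shifts, permutations, and linear isometries commuting
with $A_\theta$.

\begin{defi}
A \emph{relation} is a vector $v\in\R^4$ with $\sum v_j=0$ and $\sum
v_j^2=1$. A configuration $x$ \emph{satisfies} $v$ if $\sum v_jx_j=0$. A
relation is \emph{balanced} if all its entries are $\pm\frac12$, that is, if
it is a permutation of $v^0=\frac12(1,-1,1,-1)$.
\end{defi}

\begin{lemma}\label{lem:coplanar}
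Every $x\in\Lambda_\theta$ satisfies a relation at some time.
\end{lemma}
\begin{proof}
Let $\Delta(x)=\det(x_1-x_0,x_2-x_0,x_3-x_0)$. Since $\det A_\theta=-1$, we
have $\Delta(x(\pi))=-\Delta(x(0))$. Hence $\Delta(x(t))$ has a zero, at
which the four points are affinely dependent.
\end{proof}

Given a relation $v$, split $x\in\X$ by setting
\begin{equation}\label{eq:split}
Z=\sum_jv_jx_j\in E,\qquad Y=(x_j-v_jZ)_j\in E^4 ,
\end{equation}
so that $|x|^2=|Y|^2+|Z|^2$. Given also two numbers $p,q>0$, define the
weights
\begin{equation}\label{eq:weights}
\kappa_{jk}=\frac{p+q}2\,(1-\lambda v_jv_k),\qquad
\lambda=4\,\frac{q-p}{q+p}.
\end{equation}
For $v=v^0$ one has $\kappa_{02}=\kappa_{13}=p$, and the other four weights
equal $q$.

\begin{lemma}\label{lem:form}
For every relation $v$ and every $x\in\X$,
\[
\sum_{j<k}\kappa_{jk}|x_j-x_k|^2=2(p+q)\,|Y|^2+4q\,|Z|^2 .
\]
\end{lemma}
\begin{proof}
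From $\sum x_j=0$ and $\sum v_j=0$ we get $\sum_{j<k}|x_j-x_k|^2=4|x|^2$ and
$\sum_{j<k}v_jv_k|x_j-x_k|^2=-|Z|^2$. So the left hand side is
$2(p+q)|x|^2+2(q-p)|Z|^2$.
\end{proof}

\begin{defi}
A \emph{$\theta$-path} is a map $Y\in H^1([0,\pi],\R^d)$, for any $d$, such
that $|Y(0)|=|Y(\pi)|$ and $Y(0)\cdot Y(\pi)\leq|Y(0)|^2\cos\theta$.
\end{defi}

Multiples and orthogonal direct sums of $\theta$-paths are $\theta$-paths.

\begin{lemma}\label{lem:unfold}
If $Y$ is a nowhere vanishing $\theta$-path, then there is $w\in
H^1([0,\pi],\CC)$ with $w(\pi)=e^{i\theta}w(0)$, $|w|=|Y|$ and $|\dot
w|\leq|\dot Y|$.
\end{lemma}
\begin{proof}
Let $\ell(t)$ be the length of the spherical curve $Y/|Y|$ on $[0,t]$. Then
$\ell(\pi)\geq\theta$ and $|\dot Y|^2=(\frac{d}{dt}|Y|)^2+|Y|^2\dot\ell^2$.
Take $w=|Y|\,e^{i\theta\ell/\ell(\pi)}$.
\end{proof}

\section{Minimizing antiprisms}\label{sec:anti}

In this section the number $n\geq4$ of unit masses is any even number. An
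antiprism is a configuration
\[
x_j=\Bigl(\sqrt{2/n}\;e^{2\pi ij/n}\,w,\ (-1)^jz/\sqrt n\Bigr),\qquad
j=0,\dots,n-1 .
\]
Antiprisms are the fixed points of a cyclic group of symmetries of the
problem, so they form an invariant subsystem of Newton's equations. The
squared distances are
\[
|x_{j+k}-x_j|^2=\frac8n\sin^2\Bigl(\frac{\pi k}n\Bigr)|w|^2
+\frac2n\bigl(1-(-1)^k\bigr)z^2 .
\]
Hence $U=V(|w|^2,z^2)$, where $V$ is a sum of powers $-\frac12$ of linear
forms with non-negative coefficients. The forms for $k=1$ and $k=2$ are
independent, so the Hessian $D^2V$ is positive definite. The terms with $k=2$
are multiples of $1/|w|$. The equations of motion are
\begin{equation}\label{eq:ode}
\ddot w=-a\,w,\qquad \ddot z=-b\,z,\qquad\text{where}\quad
a=-\partial_1V,\quad b=-2\,\partial_2V .
\end{equation}
If $z(t+\pi)=-z(t)$, then after a time shift $z(0)=z(\pi)=0$. So we minimize
\[
\B(w,z)=\int_0^\pi\Bigl(|\dot w|^2+\tfrac12\dot z^2+V(|w|^2,z^2)\Bigr)\dt
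\]
on
\[
\W_\theta=\{(w,z)\in H^1([0,\pi],\CC\oplus\R):\ w(\pi)=e^{i\theta}w(0),\
z(0)=z(\pi)=0\}.
\]
Along a given path with $w\neq0$ we regard $a$ and $b$ as functions of time.
For vector valued $Y$ and $Z$ we then write
\[
Q_a(Y)=\int_0^\pi\bigl(|\dot Y|^2-a|Y|^2\bigr)\dt,\qquad
Q_b(Z)=\int_0^\pi\bigl(|\dot Z|^2-b|Z|^2\bigr)\dt .
\]

\begin{lemma}\label{lem:min}
The functional $\B$ has a minimizer in $\W_\theta$. Every minimizer $(w,z)$
has $w\neq0$ everywhere, solves \eqref{eq:ode}, and satisfies $\dot
w(\pi)=e^{i\theta}\dot w(0)$. Moreover $Q_a(Y)\geq0$ for every $\theta$-path
$Y$, and $Q_b(Z)\geq0$ for every $Z\in H^1_0([0,\pi],\R^d)$.
\end{lemma}
\begin{proof}
The frequencies in the Fourier series of $w$ lie in $\theta/\pi+2\ze$, so
\begin{equation}\label{eq:wirt}
\int_0^\pi|\dot w|^2\dt\geq(\theta/\pi)^2\int_0^\pi|w|^2\dt .
\end{equation}
Thus $\B$ is coercive. It is weakly lower semicontinuous by Fatou's lemma, so
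minimizers exist. Let $(w,z)$ be one.

Let $Y$ be a $\theta$-path with $|w|+|Y|>0$ everywhere, let $Z\in H^1_0$, and
let $\varepsilon>0$. Apply \ref{lem:unfold} to $(w,\sqrt\varepsilon\,Y)$ to
get $w_\varepsilon$, and put $z_\varepsilon=(z^2+\varepsilon|Z|^2)^{1/2}$.
Then $(w_\varepsilon,z_\varepsilon)\in\W_\theta$, with $|\dot
w_\varepsilon|^2\leq|\dot w|^2+\varepsilon|\dot Y|^2$ and $\dot
z_\varepsilon^2\leq\dot z^2+\varepsilon|\dot Z|^2$. By minimality,
\begin{equation}\label{eq:mix}
\int_0^\pi\frac{V(|w|^2,z^2)-V(|w|^2+\varepsilon|Y|^2,\,z^2+\varepsilon|Z|^2)}
{\varepsilon}\dt\leq\int_0^\pi\Bigl(|\dot Y|^2+\tfrac12|\dot Z|^2\Bigr)\dt .
\end{equation}
First take $Y=e^{i\theta t/\pi}$ and $Z=0$. Each term of $V$ gives a
non-negative contribution to the left hand side. Letting $\varepsilon\to0$ in
a term with $k=2$, Fatou's lemma gives $\int|w|^{-3}\dt<\infty$. Since $w$ is
H\"older continuous of exponent $\frac12$, it has no zeros.

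Hence $\B$ is smooth near $(w,z)$, and \eqref{eq:ode} and the natural
boundary condition for $\dot w$ hold. Now $Y$ and $Z$ in \eqref{eq:mix} are
arbitrary, and the limit $\varepsilon\to0$ reads $Q_a(Y)+\frac12Q_b(Z)\geq0$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $(w,z)\in\W_\theta$ be a solution of \eqref{eq:ode} with $w\neq0$
everywhere and $\dot w(\pi)=e^{i\theta}\dot w(0)$. Then
$\B(w,z)=\frac32\int_0^\pi V\dt$, and for every $(\tilde w,\tilde
z)\in\W_\theta$
\[
\B(\tilde w,\tilde z)\geq\B(w,z)+Q_a(\tilde w)+\tfrac12Q_b(\tilde z),
\]
with equality only if $|\tilde w|=|w|$ and $|\tilde z|=|z|$.
\end{lemma}
\begin{proof}
Integration by parts gives $Q_a(w)=Q_b(z)=0$, so that
\[
\B(w,z)=\int_0^\pi\bigl(a|w|^2+\tfrac12bz^2+V\bigr)\dt .
\]
By homogeneity $a|w|^2+\frac12bz^2=\frac12V$, which is the first claim. For
the second, integrate the strict convexity inequality
\[
V(|\tilde w|^2,\tilde z^2)\geq V(|w|^2,z^2)-a\,(|\tilde w|^2-|w|^2)
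-\tfrac12b\,(\tilde z^2-z^2).\qedhere
\]
\end{proof}

\begin{propo}\label{propo:anti}
Let $0<\theta\leq\pi$, and define $\theta_*(n)>0$ by
\[
\Bigl(\frac{\theta_*(n)}\pi\Bigr)^2=
\sum_{0<k<n}\frac1{\sin(\pi k/n)}\ \Big/
\sum_{\substack{0<k<n\\k\ \mathrm{odd}}}\frac1{\sin^3(\pi k/n)} .
\]
Then $\theta_*(n)<\pi$, and the following hold.
\begin{enumerate}
\item The minimizer of $\B$ in $\W_\theta$ is unique up to rotations of $w$,
the sign of $z$ and, if $\theta=\pi$, conjugation of $w$. It can be
normalized so that $z\geq0$ and $w=\rho e^{i\varphi}$, with $\rho>0$ and
$\varphi$ increasing from $0$ to $\theta$.
\item The normalized minimizer has $\rho(\pi-t)=\rho(t)$ and $z(\pi-t)=z(t)$.
It extends to a solution of \eqref{eq:ode} on $\R$ with
$w(t+\pi)=e^{i\theta}w(t)$, $z(t+\pi)=-z(t)$, $w(-t)=\overline{w(t)}$ and
$z(-t)=-z(t)$.
\item If $\theta\leq\theta_*(n)$, it is a uniformly rotating regular polygon.
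Otherwise $z>0$ in $(0,\pi)$.
\item It depends continuously on $\theta\in(0,\pi]$ in the $H^1$ norm, and
analytically on $\theta\in(\theta_*(n),\pi]$.
\end{enumerate}
\end{propo}
\begin{proof}
The first sum is at most $(n-1)/\sin(\pi/n)$, and the second is at least
$2/\sin^3(\pi/n)$. Since $2n^2>\pi^2(n-1)$ for $n\geq4$, we get
$\theta_*(n)<\pi$.

(1) Let $(w,z)$ be a minimizer, with $w=\rho e^{i\varphi}$. The increment
$\Phi=\varphi(\pi)-\varphi(0)$ is congruent to $\theta$ modulo $2\pi$. If
$|\Phi|>\theta$, replacing $\varphi$ by $\theta\varphi/\Phi$ lowers $\B$.
Hence $\Phi=\theta$, after a conjugation if $\theta=\pi$. The angular
momentum $J=\rho^2\dot\varphi$ is constant, and therefore positive. The pair
$(w,|z|)$ is also a minimizer, so it solves \eqref{eq:ode}. Thus either
$z\equiv0$ or $z$ has no zero in $(0,\pi)$. This gives the normalization. By
\ref{lem:min} and \ref{lem:compare}, two normalized minimizers have the same
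$\rho$ and $z$. Finally $\rho$ determines $J$ and $\varphi$, because
$J\int_0^\pi\rho^{-2}\dt=\theta$.

(2) The pair $(e^{i\theta}\,\overline{w(\pi-t)},\,z(\pi-t))$ is a normalized
minimizer, so it equals $(w,z)$. In particular $\dot z(\pi)=-\dot z(0)$.
Together with $\dot w(\pi)=e^{i\theta}\dot w(0)$, this shows that the
extension is $C^1$, hence a solution. The stated symmetries follow.

(3) Consider the rotating polygon $(\rho_0e^{i\theta t/\pi},0)$, with
$\rho_0$ chosen so that $a=(\theta/\pi)^2$. Along it $Q_a(\tilde w)\geq0$ by
\eqref{eq:wirt}. By \ref{lem:compare} it is therefore the only normalized
minimizer among paths with $z\equiv0$. The formula for the distances gives
$a/b=(\theta_*(n)/\pi)^2$ when $z=0$, so that $b=(\theta/\theta_*(n))^2$.
Hence $Q_b\geq0$ on $H^1_0$ if and only if $\theta\leq\theta_*(n)$. In that
case the polygon is the minimizer, by \ref{lem:compare}. Otherwise it is not,
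by \ref{lem:min}, and the minimizer has $z\not\equiv0$.

(4) Write $w=e^{i\theta t/\pi}W$ with $W(0)=W(\pi)$, so that the space does
not depend on $\theta$. If $\theta_l\to\theta>0$, the normalized minimizers
are bounded in $H^1$. By lower semicontinuity and comparison with a fixed
pair $(W,z)$, each weak limit is a minimizer for $\theta$ and the minimal
values converge. So the convergence is strong, and the limit is normalized.
Continuity now follows from (1).

The second variation at the minimizer, in the direction
$(\omega,\eta)\in\W_\theta$, is
\[
2Q_a(\omega)+Q_b(\eta)+\int_0^\pi D^2V[d,d]\dt,\qquad
d=\bigl(2\,\mathrm{Re}(\bar w\omega),\,2z\eta\bigr).
\]
The three terms are non-negative. Suppose that $\theta>\theta_*(n)$ and that
the sum vanishes. Then $d=0$, so $\eta=0$ and $\omega=i\psi w$, with $\psi$
real and $\psi(0)=\psi(\pi)$. By \eqref{eq:ode}, $Q_a(i\psi
w)=\int\rho^2\dot\psi^2\dt$, so $\psi$ is constant. Thus the second variation
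is positive on the subspace $\mathrm{Im}\,W(0)=0$. It is invertible there,
being a compact perturbation of a coercive form. The analytic implicit
function theorem and the continuity just proved give the last claim.
\end{proof}

\section{The vertical amplitude}\label{sec:vertical}

From now on $n=4$, and $\theta_*(4)=\theta_*$. Let $(w,z)$ be the normalized
minimizer of \ref{propo:anti}, and let $x^\theta\in\Lambda_\theta$ be the
corresponding solution \eqref{eq:anti4}. Two of its mutual distances equal
$\sqrt2\,\rho$, and four equal $\sqrt{\rho^2+z^2}$. Put
\begin{equation}\label{eq:pq}
p=(2\rho^2)^{-3/2},\qquad q=(\rho^2+z^2)^{-3/2};\qquad\text{then}\quad
a=2(p+q),\quad b=4q .
\end{equation}
These are the coefficients that appear in \ref{lem:form}. We need to know
that the antiprism never becomes much taller than the regular tetrahedron,
for which $z^2=\rho^2$.

\begin{propo}\label{propo:amplitude}
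For every $\theta\in(0,\pi]$ and every $t$ one has $z^2<\frac95\rho^2$.
Consequently $\lambda=4(q-p)/(q+p)$ satisfies $-1<\lambda<2$.
\end{propo}
\begin{proof}
Let $\sigma=z/\rho$ and $S=\max\sigma^2$. Since
$p/q=((1+\sigma^2)/2)^{3/2}$, the inequality $S<\frac95$ gives
\[
\tfrac13<2^{-3/2}\leq p/q<(7/5)^{3/2}<\tfrac53,
\]
and this is equivalent to $-1<\lambda<2$. By \ref{propo:anti}, $S$ is a
continuous function of $\theta$ which vanishes for $\theta\leq\theta_*$. So
it is enough to show that $S=\frac95$ is impossible. Assume that $S=\frac95$.

\emph{Step 1: the polar angle as time.} Let $h(y)=(1+y)^{-3/2}$ and $c=h(1)$,
so that
\[
c=0.3535\ldots,\qquad h(S)=0.2134\ldots
\]
Put $u=J^2/(2\rho)$, and let primes denote derivatives with respect to
$\varphi$. From $\dot\varphi=J/\rho^2$, $\ddot\rho=J^2/\rho^3-a\rho$ and
$\ddot z=-bz$ we obtain
\begin{equation}\label{eq:binet}
u''+u=H,\qquad \sigma''=-(1+g)\,\sigma,
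\end{equation}
where
\[
H=c+h(\sigma^2),\qquad g=\frac{h(\sigma^2)-c}{u}.
\]
By \ref{propo:anti}(2) it is enough to consider $0\leq\varphi\leq T$, where
$T=\theta/2\leq\pi/2$. The boundary conditions are $u'(0)=u'(T)=0$ and
$\sigma(0)=\sigma'(T)=0$.

\emph{Step 2: the radius varies little.} The solution of the Neumann problem
for $u$ is
\[
u(\varphi)=\frac1{\sin T}\int_0^T\cos\bigl(\min(\varphi,\psi)\bigr)
\cos\bigl(T-\max(\varphi,\psi)\bigr)\,H(\psi)\,d\psi .
\]
The kernel is non-negative and has integral $1$, so $u\geq c+h(S)>c$.
Therefore $1+g>0$, and $\sigma$ is strictly concave. Hence $\sigma$ increases
strictly from $0$ to $\sqrt S$, and $H$ decreases. Now $f=u'$ satisfies
$f''+f\leq0$ and vanishes at both ends of an interval shorter than $\pi$. By
the maximum principle $f\geq0$, so $u$ is non-decreasing. Moreover,
\[
u(T)-u(0)=\frac1{\sin T}\int_0^T\bigl(\cos\psi-\cos(T-\psi)\bigr)H(\psi)\,d\psi .
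\]
This kernel is odd about $T/2$ and positive on $[0,T/2)$, where its integral
is $1/\cos(T/2)-1\leq\sqrt2-1$. The oscillation of $H$ is $1-h(S)$. Thus
\begin{equation}\label{eq:ratio}
\frac{\max u}{\min u}\leq1+(\sqrt2-1)\,\frac{1-h(S)}{c+h(S)}
<1+0.42\cdot\frac{0.79}{0.56}<1.6 .
\end{equation}

\emph{Step 3: the time needed to reach the top.} Regard $g$ as a function of
$y=\sigma^2\in[0,S]$, and let $M(y)>-1$ be its mean value on $[y,S]$. By
\eqref{eq:binet}, $\sigma'^2=(S-y)(1+M(y))$. Substituting $y=S\sin^2\chi$, we
get
\[
\frac\pi2\geq T=\int_0^{\pi/2}\frac{d\chi}{\sqrt{1+M}}
\geq\frac\pi2-\frac12\int_0^{\pi/2}M\,d\chi .
\]
By Fubini's theorem, it follows that
\[
0\leq\int_0^{\pi/2}M\,d\chi=\frac1S\int_0^Sg(y)\sqrt{\frac{y}{S-y}}\,dy .
\]
The function $g$ is positive for $y<1$ and negative for $y>1$. So
\eqref{eq:ratio} implies
\begin{equation}\label{eq:NP}
N\leq1.6\,P,
\end{equation}
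where
\[
P=\int_0^1(h(y)-c)\sqrt{\frac y{S-y}}\,dy,\qquad
N=\int_1^S(c-h(y))\sqrt{\frac y{S-y}}\,dy .
\]

\emph{Step 4: the two integrals.} Write $h(y)-c=(1-y)D(y)$, where
\[
D(y)=\frac32\int_0^1\bigl(2+\tau(y-1)\bigr)^{-5/2}d\tau .
\]
This function is positive and decreasing. It is log-convex, being an integral
of log-convex functions. Hence $F(y)=D(y)/\sqrt{S-y}$ is convex on $[0,1]$,
with
\[
F(0)=\frac{1-c}{\sqrt{9/5}}<0.49,\qquad F(1)=\frac{3c/4}{\sqrt{4/5}}<0.3 .
\]
Bounding $F$ by its chord,
\[
P\leq\int_0^1\sqrt y\,(1-y)\bigl(0.49\,(1-y)+0.3\,y\bigr)dy
=0.49\cdot\frac{16}{105}+0.3\cdot\frac4{35}<0.11 .
\]
In $N$ put $y=1+\frac45\tau$. There $D(y)\geq D(S)=\frac54(c-h(S))>0.17$, and
$\sqrt y\geq1+\tau/3$ by concavity. Therefore
\[
N\geq0.17\B ig(\tfrac45\Big)^{3/2}\int_0^1\frac{\tau(1+\tau/3)}{\sqrt{1-\tau}}\,d\tau
=0.17\Bigl(\frac45\Bigr)^{3/2}\frac{76}{45}>0.2 .
\]
Since $1.6\cdot0.11<0.2$, this contradicts \eqref{eq:NP}.
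\end{proof}

\section{An inequality for affine relations}\label{sec:relations}

For a relation $v$ put
\[
s_k=(v_0+v_k)^2\quad(k=1,2,3),\qquad e(v)=s_1s_2+s_1s_3+s_2s_3 .
\]
The numbers $v_0+v_k$ are the coordinates of $v$ in an orthonormal basis of
the hyperplane $\sum v_j=0$ consisting of balanced relations. Hence
$s_1+s_2+s_3=1$, and $e(v)=0$ if and only if $v$ is balanced. Writing the
$v_j$ in these coordinates and using Heron's identity, we get the first of
the formulas
\begin{equation}\label{eq:sym}
16\,v_0v_1v_2v_3=1-4e,\qquad 0\leq e\leq\tfrac13,\qquad 9\,s_1s_2s_3\leq e .
\end{equation}
The other two are the usual inequalities between symmetric functions.

Note also that $-\frac12\leq v_jv_k\leq\frac14(v_j+v_k)^2\leq\frac14$ for
$j\neq k$. So for $-1\leq\lambda\leq2$ all the numbers $1-\lambda v_jv_k$ lie
in $[\frac12,2]$. We first compare their products
\[
\Pi_v(\lambda)=\prod_{j<k}(1-\lambda v_jv_k).
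\]

\begin{lemma}\label{lem:product}
If $-1\leq\lambda\leq2$, then
$\Pi_v(\lambda)\geq\Pi_{v^0}(\lambda)+\lambda^4e(v)/140$.
\end{lemma}
\begin{proof}
Put $y_0=\lambda^2/16$, $y=y_0(1-4e)\in[-y_0/3,\,y_0]$ and $m=1+\lambda/2+y$.
The identity $2s_1=(v_0+v_1)^2+(v_2+v_3)^2$ gives
$v_0v_1+v_2v_3=s_1-\frac12$. Hence, by \eqref{eq:sym},
\[
(1-\lambda v_0v_1)(1-\lambda v_2v_3)=m-\lambda s_1,
\]
and likewise for the two other pairings. Since $m^2-\lambda
m+\lambda^2e=(1-y)^2$, the product of the three factors is
\[
\Pi_v(\lambda)=(1-y)^2\bigl(1+\lambda/2+y\bigr)-\lambda^3s_1s_2s_3 .
\]
For $v^0$ we have $y=y_0$ and $s_1s_2s_3=0$. Since $y_0-y=\lambda^2e/4$, we
find
\[
\Pi_v(\lambda)-\Pi_{v^0}(\lambda)=\tfrac14\lambda^2e\,\Gamma-\lambda^3s_1s_2s_3,
\]
where
\[
\Gamma=1+\lambda+\bigl(1-\tfrac\lambda2\bigr)(y+y_0)-(y^2+yy_0+y_0^2).
\]
If $-1\leq\lambda\leq0$, then $-\lambda^3s_1s_2s_3\geq0$ and
$y_0\leq\frac1{16}$, so that
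$\Gamma\geq\frac23y_0-3y_0^2\geq\frac{23}{48}y_0$. The difference is at least
$\frac{23}{3072}\lambda^4e$. If $0\leq\lambda\leq2$, then $y_0\leq\frac14$
and $\Gamma\geq\frac{13}{16}+\lambda$. By \eqref{eq:sym} the difference is at
least
\[
\lambda^2e\Bigl(\frac{13}{64}+\frac\lambda4-\frac\lambda9\Bigr)
\geq\frac{13}{256}\lambda^4e .\qedhere
\]
\end{proof}

\begin{propo}\label{propo:cube}
There is an absolute constant $\gamma>0$ such that, for every relation $v$
and every $\lambda\in[-1,2]$,
\[
\sum_{j<k}(1-\lambda v_jv_k)^{1/3}\geq
\sum_{j<k}(1-\lambda v^0_jv^0_k)^{1/3}+\gamma\,\lambda^4e(v).
\]
\end{propo}
\begin{proof}
By scaling, there is $C>0$ such that
$r^{1/3}=C\int_0^\infty\log(1+r/\tau)\,\tau^{-2/3}d\tau$ for all $r>0$. With
$\lambda_\tau=\lambda/(1+\tau)\in[-1,2]$ we have
\[
1+\frac{1-\lambda v_jv_k}\tau=\frac{1+\tau}\tau\,(1-\lambda_\tau v_jv_k).
\]
So the difference of the two sums is
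\[
C\int_0^\infty\log\frac{\Pi_v(\lambda_\tau)}{\Pi_{v^0}(\lambda_\tau)}\
\tau^{-2/3}\,d\tau .
\]
By \ref{lem:product}, and because $\Pi_v\leq2^6$, the logarithm is at least
$\lambda_\tau^4\,e(v)/(140\cdot2^6)$.
\end{proof}

\section{Proof of theorems \ref{theo:1} and \ref{theo:2}}\label{sec:main}

\begin{propo}\label{propo:main}
For each $\theta\in(0,\pi]$ there is $C_\theta>0$ with the following
property. If $x\in\Lambda_\theta$ and $x(0)$ satisfies the relation $v$, then
\[
\action(x)\geq\action(x^\theta)+C_\theta\,e(v).
\]
If $v=v^0$ and $\action(x)=\action(x^\theta)$, then $x$ and $x^\theta$ have
the same mutual distances at all times.
\end{propo}
\begin{proof}
Let $p(t),q(t),a(t),b(t)$ be the functions \eqref{eq:pq} along $x^\theta$,
and define $\lambda(t)$ and $\kappa_{jk}(t)$ by \eqref{eq:weights}. By
\ref{propo:amplitude}, $\lambda(t)\in(-1,2)$, so the weights are positive.
For $r,\kappa>0$ the inequality of the means gives
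\begin{equation}\label{eq:amgm}
\frac1r+\frac{\kappa r^2}2\geq\frac32\,\kappa^{1/3},
\end{equation}
with equality only if $r^{-3}=\kappa$. Apply this to the six mutual distances
of $x(t)$, and split $x$ as in \eqref{eq:split}. By \ref{lem:form},
\begin{equation}\label{eq:lower}
\action(x)\geq\frac12Q_a(Y)+\frac12Q_b(Z)
+\frac32\int_0^\pi\sum_{j<k}\kappa_{jk}^{1/3}\dt .
\end{equation}

We have $Z(0)=0$ and $Z(\pi)=A_\theta Z(0)=0$. Also $Y(\pi)=A_\theta Y(0)$,
and $\xi\cdot A_\theta\xi\leq|\xi|^2\cos\theta$ for every $\xi\in E$, so $Y$
is a $\theta$-path. By \ref{lem:min}, the first two terms in \eqref{eq:lower}
are non-negative. By \ref{propo:cube}, the third is at least
\[
\frac32\int_0^\pi\bigl(2p^{1/3}+4q^{1/3}\bigr)\dt+C_\theta\,e(v),\qquad
C_\theta=\frac{3\gamma}2\int_0^\pi\Bigl(\frac{p+q}2\Bigr)^{1/3}\lambda^4\dt .
\]
The first summand is $\frac32\int_0^\pi U(x^\theta)\dt$, which equals
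$\action(x^\theta)$ by \ref{lem:compare}. The constant $C_\theta$ is positive
because $x^\theta(0)$ is a square, so that $\lambda(0)\neq0$.

If $v=v^0$, then $\kappa_{jk}=|x^\theta_j-x^\theta_k|^{-3}$, and equality of
the actions forces equality in \eqref{eq:amgm} for all six pairs.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:2}]
By \ref{lem:coplanar} and a time shift, \ref{propo:main} applies to every
$x\in\Lambda_\theta$. Hence $x^\theta$ is a minimizer. In view of
\ref{propo:anti}, only uniqueness is left to prove.

Let $x$ be a minimizer, shifted so that $x(0)$ satisfies a relation $v$. By
\ref{propo:main}, $v$ is balanced, so after a permutation $v=v^0$. Then $x$
has the same mutual distances as $x^\theta$. In particular it is
collisionless, and therefore it solves Newton's equations. It is determined
by the three vectors
\begin{equation}\label{eq:XZ}
X_1=\frac{x_0-x_2}{\sqrt2},\qquad X_2=\frac{x_1-x_3}{\sqrt2},\qquad
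Z=\frac{x_0-x_1+x_2-x_3}2 ,
\end{equation}
which for $x^\theta$ are $(w,0)$, $(iw,0)$ and $(0,z)$. Their scalar products
depend only on the mutual distances. So for $x$ too they are orthogonal, with
lengths $\rho$, $\rho$ and $|z|$. Newton's equations for $x$ read
\begin{equation}\label{eq:linear}
\ddot X_1=-aX_1,\qquad \ddot X_2=-aX_2,\qquad \ddot Z=-bZ .
\end{equation}
Since $Z(0)=0$, we get $Z=z\,\nu$ for a constant unit vector $\nu$. Since
$J\neq0$, each component of $X_1$ and $X_2$ is a linear combination of $w$
and $\bar w$. These two functions are multiplied by $e^{i\theta}$ and
$e^{-i\theta}$ when $t$ increases by $\pi$.

Let $\theta<\pi$. Then $e^{i\theta}$, $e^{-i\theta}$ and $-1$ are distinct.
The condition $X_k(t+\pi)=A_\theta X_k(t)$ therefore forces $X_1$ and $X_2$
to be horizontal, and constant complex multiples of $w$. Hence $Z$ is
vertical.

Let $\theta=\pi$. Then $z\not\equiv0$, and all linear isometries are allowed.
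Rotate $\nu$ to the vertical, so that $X_1$ and $X_2$ are horizontal. Write
$X_1=\alpha w+\beta\bar w$. Since $|X_1|=|w|$ and $\varphi$ is not constant,
$\alpha\beta=0$. After a reflection, $\beta=0$.

In both cases, a rotation about the vertical axis and possibly the reflection
in the horizontal plane give $X_1=(w,0)$ and $Z=(0,z)$. Then $X_2=(\pm
iw,0)$. Exchanging the bodies $1$ and $3$ if necessary, we get $x=x^\theta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:1}]
The antisymmetric loops are the elements of $\Lambda_\pi$, and their action
over a period is $2\action$. Since $\theta_*<\pi$, the statement is the case
$\theta=\pi$ of theorem \ref{theo:2} and of \ref{propo:anti}(2). The
minimizer is made of antiprisms, so it is also the minimizer in the smaller
class considered in \cite{chenven}.
\end{proof}

\section{Proof of theorem \ref{theo:3}}\label{sec:nondeg}

Write $x=x^\theta$, and let $\mathfrak g$ be the set of $\Omega\in so(3)$
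that commute with $A_\theta$.

\begin{proof}[Proof of \textup{(1)}]
By invariance, $\dot x$ and the fields $\Omega x$, $\Omega\in\mathfrak g$,
are in the kernel. Conversely, let $\xi$ be in the kernel. It solves the
linearized equations, so it is smooth. Put $x^s=x+s\xi$.

The function $\Delta(x(t))$ is a non-zero multiple of $\rho^2z$, so it has a
simple zero at $t=0$. This continues to a zero $t(s)$ of $\Delta(x^s(t))$.
After subtracting from $\xi$ a multiple of $\dot x$, we may assume that
$t'(0)=0$. The configuration $x^s(t(s))$ is coplanar and not collinear. So it
satisfies a unique relation $v(s)$ near $v^0$, which depends smoothly on $s$.
By \ref{propo:main},
\[
C_\theta\,e(v(s))\leq\action(x^s)-\action(x)=O(|s|^3).
\]
Since $e(v)\geq s_2(1-s_2)$ with $s_2=(v\cdot v^0)^2$, this gives $v'(0)=0$.
Differentiating the relation at $s=0$, we get $\sum v^0_j\xi_j(0)=0$.

Let $\delta X_1,\delta X_2,\delta Z$ be the components \eqref{eq:XZ} of
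$\xi$. We have shown that $\delta Z(0)=\delta Z(\pi)=0$. The second variation
in the direction $\xi$ is
\[
Q_a(\delta X_1)+Q_a(\delta X_2)+Q_b(\delta Z)
+3\int_0^\pi\sum_{j<k}
\frac{\bigl((x_j-x_k)\cdot(\xi_j-\xi_k)\bigr)^2}{|x_j-x_k|^5}\dt .
\]
By \ref{lem:min} all terms are non-negative, so they all vanish. Hence $\xi$
preserves the mutual distances to first order, and with them the scalar
products of $X_1,X_2,Z$. The linearized equations then reduce to
\eqref{eq:linear}. Thus $\delta Z=z\nu$ with $\nu$ constant, and $\nu$ is
horizontal because $Z\cdot\delta Z=0$.

Subtract from $\xi$ the infinitesimal rotation about a horizontal axis that
makes $\delta Z=0$. The remaining field still solves \eqref{eq:linear} and
preserves the scalar products, so $\delta X_1$ and $\delta X_2$ are
horizontal. Write $\delta X_1=\alpha w+\beta\bar w$. The identity
$\mathrm{Re}(\bar w\,\delta X_1)=0$ forces $\beta=0$ and $\alpha\in i\R$.
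Then $\delta X_2=\alpha\,iw$, since $|X_2|^2$ and $X_1\cdot X_2$ are
preserved. So the field we started from is $\Omega x$, with $\Omega\in so(3)$
constant. Finally, $\Omega x\in\Lambda_\theta$ and the positions $x_j(\pi/2)$
span $E$, so that $\Omega\in\mathfrak g$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
Identify $\X$ with $E^4$ modulo translations. Then $\Lambda_\theta$ does not
depend on the masses, and near $x$ the action is analytic in the path and in
the masses. Let $\mathcal N$ be the local analytic submanifold through $x$ of
the paths $y$ such that
\[
\Delta(y(0))=0,\qquad y(0)\cdot\Omega x(0)=0\quad\text{for all }
\Omega\in\mathfrak g .
\]
Its tangent space is complementary to the kernel found in (1). Indeed, the
zero of $\Delta(x(t))$ is simple, rotations preserve $\Delta$, and $\Omega
x(0)=0$ only for $\Omega=0$. For the same reasons, every path close to $x$
can be moved into $\mathcal N$ by a small time shift and a small rotation.

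By (1), the second variation is coercive on the tangent space of $\mathcal
N$. So for nearby masses the implicit function theorem gives exactly one
critical point on $\mathcal N$ near $x$, and it is analytic in the masses. It
is a local minimizer in $\mathcal N$, hence in $\Lambda_\theta$. Being close
to $x$, it is collisionless and non-planar. The same applies to every
relabelling of $x$. A cyclic relabelling acts on $x$ as an isometry commuting
with $A_\theta$, which leaves six cases.

Finally, let the masses tend to $(1,1,1,1)$. Global minimizers exist and are
bounded in $H^1$, because $A_\theta$ fixes no line. By lower semicontinuity
and comparison with $x$, their weak limits are minimizers for unit masses and
the actions converge. Hence the convergence is strong. By theorem
\ref{theo:2}, up to symmetries they eventually lie in the neighbourhoods just
considered.
\end{proof}

\section{Remarks}\label{sec:remarks}

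\begin{remark}
By step 2 of \ref{propo:amplitude}, which does not use the value of $S>0$,
the ratio $z/\rho$ of the Hip-Hop increases strictly on $[0,\pi/2]$. The
functions $z$ and $\mathrm{Im}\,w$ are positive in $(0,\pi)$ and vanish at
the ends, so \eqref{eq:ode} gives $\int_0^\pi(a-b)\,z\,\mathrm{Im}\,w\dt=0$.
Since $a-b$ has the sign of $z^2-\rho^2$, we get $1<\max z^2/\rho^2<\frac95$.
Thus the shape moves monotonically from the square, passes through the
regular tetrahedron, stops, and returns. It is a regular tetrahedron exactly
four times in each period.
\end{remark}

\begin{remark}
Vertical variations are used in \cite{chenkyoto,ferrario} to show that a
relative equilibrium is not a minimizer. By theorem \ref{theo:2}, in our
setting this test is sharp: the square is the global minimizer in
$\Lambda_\theta$ as long as no vertical variation lowers its action to second
order.
\end{remark}

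\begin{remark}
For $\theta=\pi$, the dimension of the space enters the lower bound only
through \ref{lem:coplanar}. Hence the Hip-Hop has the least action among all
antisymmetric loops of four equal masses, in any dimension, that are coplanar
at least once. In dimension $d\geq4$ the unconstrained minimum is lower: it
is attained by a rotating regular tetrahedron.
\end{remark}

\begin{remark}
Proposition \ref{propo:anti} holds for every even $n$. So the minimizing
antiprisms of \cite{CF,TV} always form a continuous family joining the
regular $n$-gon to the $n$-body Hip-Hop. For $n\geq6$ we do not claim that
they minimize in the whole of $\Lambda_\theta$, and we do not identify the
antisymmetric minimizers for $n\geq5$. Also, section \ref{sec:vertical} uses
the Newtonian exponent, and we make no claim for other homogeneous
potentials.
\end{remark}

\end{document}
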